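\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\Pcal}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[2][]{\lVert #2\rVert_{#1}}

\title{Exponential magnetic amplification from small smooth data for viscous non-resistive incompressible MHD}
\author{Claude}
\date{Autonomous unpublished manuscript}

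\begin{document}
\maketitle

\begin{abstract}
We prove that the zero state of the unforced viscous, non-resistive incompressible magnetohydrodynamic equations on $\R^3$ is unstable from every Sobolev space into $L^\infty$. Given $s\ge3$ and a small $\varepsilon>0$, there are smooth data with
\[
  \norm[H^s]{u_0}+\norm[H^s]{b_0}<\varepsilon
\]
whose classical solution reaches
\[
  \norm[L^\infty]{b(t_\varepsilon)}>e^{1/\varepsilon}
\]
at a time $t_\varepsilon\le\varepsilon^{-C}$, while the velocity stays smaller than $\varepsilon$. As a consequence, a Baire-generic smooth finite-energy solution either blows up in finite time or satisfies $\limsup_{t\to\infty}e^{-t^\theta}\norm[L^\infty]{b(t)}=\infty$. The constants $C,\theta>0$ are absolute. In the construction, the Lorentz force sustains a strong axial jet and a weak torsional wave. Each is negligible where the other is generated, but between them they resonate and create hyperbolic stagnation points, which stretch a seed field exponentially at a polynomial cost. The main estimate shows that short-wave perturbations of the jet remain controlled despite its large total strain.
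\end{abstract}

\section{Introduction and main result}
\label{sec:intro}

\subsection{The equation and the small-data problem}

The velocity $u$, magnetic field $b$ and total pressure $p$ of a viscous, perfectly conducting incompressible fluid in $\R^3$ obey
\begin{equation}
\label{eq:MHD}
\left\{
\begin{aligned}
  &\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla p=b\cdot\nabla b,\\
  &\partial_tb+u\cdot\nabla b=b\cdot\nabla u,\\
  &\diver u=\diver b=0,\qquad (u,b)|_{t=0}=(u_0,b_0),
\end{aligned}
\right.
\end{equation}
with $\nu>0$. The energy $\norm[L^2]{u}^2+\norm[L^2]{b}^2$ is nonincreasing. Local well-posedness in Sobolev and Besov spaces is established in \cite{FMRR,CMRR,LTY}.

At or below the regularity threshold of that theory, the magnetic field is known to be unstable. Chen, Nie and Ye \cite{CNY} proved norm inflation in threshold Sobolev spaces. Ban, Guo and Guo \cite{BGG} reached the endpoint $\dot B^{-1}_{\infty,1}\times\dot B^0_{\infty,1}$, with data converging to the zero state; see also \cite{WYY,Wang}. In these results the growth takes place in an arbitrarily short time, and it is caused by the roughness of the data.

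This leaves the basic stability question: does a solution that is small in a \emph{high} Sobolev norm remain small? For Navier--Stokes and for resistive MHD the answer is yes. It is also yes for suitable perturbations of a nonzero constant field in \eqref{eq:MHD}, because Alfv\'en waves transfer viscous damping to $b$; see \cite{LXZ,AZ,DZ}. At the zero state the linearized magnetic equation is $\partial_tb=0$. It gives neither damping nor growth, so the question is entirely nonlinear.

The long-time growth mechanisms known to us for smooth solutions concern derivatives of $b$. For Moffatt's relaxation equations \cite{Moffatt}, Beekie, Friedlander and Vicol \cite{BFV} found solutions with unbounded current. Enciso and Peralta-Salas \cite{EPS} obtained topological obstructions to the existence of smooth relaxed states. The result of Dolce, Knobel and Zillinger discussed in \cite{BGG} concerns the current near a sheared state. We are not aware of an earlier example in which the field strength itself becomes large from data that are small in high Sobolev norms.

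\subsection{Main theorem}

For an integer $s\ge3$, let $\mathcal H^s$ be the space of pairs of divergence-free fields in $H^s(\R^3)$, and let $\mathcal H^\infty=\bigcap_s\mathcal H^s$ with its Fr\'echet topology. Every datum in $\mathcal H^s$ has a unique maximal solution in $C([0,T^*);\mathcal H^s)$, which we call the classical solution. Its lifespan $T^*$ does not depend on $s$.

\begin{theorem}[Exponential amplification]
\label{thm:main}
There is an absolute constant $C_*$ with the following property. For every integer $s\ge3$ and every $0<\varepsilon<\varepsilon_0(s,\nu)$, there are data $(u_0,b_0)\in\mathcal H^\infty$, with $b_0$ compactly supported and
\begin{equation}
\label{eq:small}
  \norm[H^s]{u_0}+\norm[H^s]{b_0}<\varepsilon,
\end{equation}
and a time $t_\varepsilon<T^*$, $t_\varepsilon\le\varepsilon^{-C_*}$, such that
\begin{equation}
\label{eq:large}
  \norm[L^\infty]{b(t_\varepsilon)}>e^{1/\varepsilon},
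  \qquad
  \sup_{0\le t\le t_\varepsilon}\norm[L^\infty]{u(t)}<\varepsilon .
\end{equation}
\end{theorem}

The growth is not confined to special data.

\begin{theorem}[Generic unbounded growth]
\label{thm:generic}
Let $\theta=1/(2C_*)$ and $s\in\{3,4,\dots,\infty\}$. For all data in a dense $G_\delta$ subset of $\mathcal H^s$, either $T^*<\infty$ or
\begin{equation}
\label{eq:generic}
  \limsup_{t\to\infty}\,e^{-t^\theta}\norm[L^\infty]{b(t)}=\infty .
\end{equation}
\end{theorem}

Thus there is no nonempty open set of smooth finite-energy data, near zero or elsewhere, on which all solutions are global with a polynomially bounded magnetic field. Since $H^3(\R^3)$ embeds in both endpoint spaces of \cite{BGG} and $\dot B^0_{\infty,1}\subset L^\infty$, the endpoint norm also inflates from data that are small at any prescribed regularity. By the local theory, this can only happen over long times. We do not decide which alternative in Theorem~\ref{thm:generic} occurs. In particular, we do not prove finite-time blow-up from smooth data.

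\paragraph{Relation to earlier mechanisms.}
A wave in a shear flow produces Kelvin's cat's-eye pattern at its critical layer \cite{Kelvin}. Exponential stretching of a frozen field at a stagnation point is classical in kinematic dynamo theory \cite{ZRMS}, where the velocity is prescribed. Here that flow must be sustained by a small Lorentz force, for a number of turnover times that is a power of the cost of the data. Our jet is a two-and-a-half-dimensional flow, a class used for growth examples in \cite{DM,BFV}. Theorem~\ref{thm:generic} uses spatial separation as in \cite{BGG}, and a Baire argument of the type in \cite{Hani}.

\subsection{Proof architecture}

After a rescaling, small data and long times correspond to large data, unit time and a very small Reynolds number. The magnetic field is supported in a thin solid torus, which we first regard as a straight cylinder with coordinates $(y,z)\in\R^2\times\R$. Let $k$ be a large frequency and $\Gamma$ a high power of $k$. The field has three parts with disjoint supports.

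An \emph{annular field} at $|y|\simeq1$ drives the axial jet $\Gamma\operatorname{Im}(y_1+iy_2)^n\,e_z$ in the region it surrounds. A \emph{core field} very close to the axis drives a torsional wave of axial frequency $k$ and amplitude roughly $\Gamma^{-1}$. The jet hardly deforms the core, because it vanishes there to high order. The wave hardly reaches the annulus, because $k$ is large. Near the point $y=(1/k,0)$, where the jet changes sign, particles obey
\[
   \dot z\approx\gamma y_2,\qquad \dot y_2\approx\frac k\gamma\sin kz,
   \qquad \gamma=n\Gamma k^{1-n}.
\]
This is a pendulum whose saddles have exponent $k$. A \emph{seed field} placed there is multiplied by $e^{kt}$, whereas the driving fields cost only powers of $k$.

There are two obstacles. First, a standard stability estimate for the annular field loses at least $e^{C\Gamma}$, which is far more than the available smallness. We remove this loss by using the momentum equation to eliminate the large term in the pressure. Second, the seed finally becomes much stronger than the driving fields. We follow it in a H\"older norm while it is weak, and afterwards use only the small volume of its support.

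Section~\ref{sec:prelim} sets up the scaling, the coordinates and the Stokes estimates. Section~\ref{sec:resonance} constructs the data. Section~\ref{sec:control} controls the driving fields, and Section~\ref{sec:seed} amplifies the seed. The theorems are proved in Section~\ref{sec:proof}. Two standard facts about classical solutions are proved in Appendix~\ref{app}.

\section{Functional setting and Stokes estimates}
\label{sec:prelim}

\subsection{Slow scaling and parameters}

We work with the system
\begin{equation}
\label{eq:slow}
  \kappa(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla p=\diver(b\otimes b),
  \qquad
  \partial_tb+u\cdot\nabla b=b\cdot\nabla u
\end{equation}
for divergence-free $u,b$ and $0\le t\le1$. Its energy $\kappa\norm[L^2]{u}^2+\norm[L^2]{b}^2$ is nonincreasing. For any $L>0$, a solution of \eqref{eq:slow} gives the solution
\begin{equation}
\label{eq:rescale}
  (u^*,b^*)(t,X)=\frac\nu L\,\big(\kappa u,\ \kappa^{1/2}b\big)\Big(\frac{\nu\kappa t}{L^2},\frac XL\Big)
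\end{equation}
of \eqref{eq:MHD}.

Fix $m=10$ and $0<\alpha\le1/40$. For a large integer $k$, put
\begin{equation}
\label{eq:parameters}
  \rho=k^{-n},\qquad \Gamma=\rho^{-n/2},\qquad R=\Gamma^{P_2},\qquad \kappa=\Gamma^{-P_3}.
\end{equation}
The even integer $n$ and the integers
\[
  P_0\ge10,\qquad P_1=100P_0,\qquad P_2=12(P_0+P_1),\qquad P_3
\]
are absolute constants, chosen in this order. They do not depend on $\alpha$. All assertions are made for sufficiently large $k$. We use three conventions.
\begin{itemize}
\item $X\lesssim Y$, or $X=O(Y)$, allows a constant independent of $k$.
\item $X\lessapprox Y$ means $X\lesssim\rho^{-c}Y$, where $c$ is independent of $n$ and of the $P_i$. Only finitely many such $c$ occur. We choose $n$ so large that $\rho^{-c}=\Gamma^{2c/n}\le\Gamma^{1/100}$ for all of them.
\item $\Pi$ denotes any quantity that is $O(\Gamma^p)$, with $p$ independent of $P_3$ and $\alpha$.
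\end{itemize}

\subsection{Tube coordinates and the steady Stokes operator}

For $y=(y_1,y_2)$ with $|y|<R/4$ and $z\in\R/2\pi R\Z$, set
\[
  \Psi(y,z)=\big(r\cos(z/R),\ r\sin(z/R),\ y_2\big),\qquad r=(R^2+2Ry_1)^{1/2}.
\]
In these coordinates the Euclidean metric is $\operatorname{diag}(R^2/r^2,1,r^2/R^2)$, which has determinant one. We describe a vector field by its coordinate components $f=(f_y,f_z)$. The divergence constraint and the induction equation then have \emph{exactly} their Cartesian form.

Let $\M=\R^2\times(\R/2\pi\Z)$ with the flat metric, and $K_a=\{|y|<a\}$. Fields on the tube that are $2\pi$-periodic in $z$ are regarded as fields on $\M$. For fields supported in $K_5$, H\"older norms on $\R^3$ and on $\M$ are comparable, and Sobolev norms are comparable up to the factor $R^{1/2}$. In Sections~\ref{sec:resonance} and~\ref{sec:control}, norms and derivatives refer to $\M$ unless $\R^3$ is specified.

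Write $\bar f$ for the average of $f$ in $z$, and $\tilde f=f-\bar f$. If $f$ has period $2\pi/k$ in $z$, then
\begin{equation}
\label{eq:gap}
  \norm[H^{j-1}(\M)]{\tilde f}\le k^{-1}\norm[H^j(\M)]{\tilde f}\quad(j\in\Z),
  \qquad
  \norm[L^2(Z)]{\tilde f}\le k^{-\ell}\norm[L^2(Z)]{\partial_z^\ell f}
\end{equation}
for every $\ell\ge0$ and every $z$-invariant set $Z$.

For $F$ supported in $K_4$, let $v=\cS F$ solve $-\Delta v+\nabla p=F$, $\diver v=0$ on $\M$. Here $\tilde v=(-\Delta)^{-1}\Pcal\tilde F$, where $\Pcal$ is the Leray projector. The means $\bar v_y$ and $\bar v_z$ are the convolutions of $\bar F_y$ and $\bar F_z$ with the planar fundamental solutions of the Stokes and Laplace operators, respectively. In particular, a mean axial force produces no transverse velocity. Standard elliptic estimates give, for $j\ge0$,
\begin{align}
\label{eq:S1}
  \norm[H^{j+2}(K_5)]{\cS F}&\lesssim\norm[H^j]{F},\\
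\label{eq:S2}
  \norm[C^j(Z)]{\cS F}&\lesssim\norm[L^2]{F}
  \qquad\text{if }Z\subset K_5,\ \operatorname{dist}(Z,\supp F)\ge\tfrac14 .
\end{align}
If $F=\diver\sigma$ with $\sigma$ supported in $K_4$, then also
\begin{equation}
\label{eq:S3}
\begin{gathered}
  \norm[H^j(\M)]{\nabla v}+\norm[H^j(\M)]{p}\lesssim\norm[H^j]{\sigma},\\
  |\nabla^jv|+|y|\,|\nabla^jp|\lesssim|y|^{-1-j}\norm[L^2]{\sigma}\qquad(|y|\ge5).
\end{gathered}
\end{equation}
Let $\cS_{\R^3}=(-\Delta)^{-1}\Pcal$ be the Euclidean Stokes operator.

\begin{lemma}[Straightening the tube]
\label{lem:straight}
Let the tensor $\sigma\in H^m(\M)$ be supported in $K_4$. In tube components,
\[
  \norm[H^{m+1}(K_5)]{\cS_{\R^3}\diver(\Psi_*\sigma)-\cS\diver\sigma}\lesssim R^{-1/6}\norm[H^m]{\sigma}.
\]
\end{lemma}

\begin{proof}
Normalize $\norm[H^m]{\sigma}=1$ and let $(v,p)$ be the flat solution. Multiply it by a cutoff $\zeta(y/R)$ equal to one for $|y|\le R/8$ and supported in $|y|<R/4$, and transport it to $\R^3$ by $\Psi$. In tube components, the Euclidean vector Laplacian, gradient and tensor divergence are
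\[
  \Delta+O(|y|/R)\nabla^2+O(R^{-1})\nabla+O(R^{-2}),\qquad
  (I+O(|y|/R))\nabla,\qquad \diver+O(R^{-1}),
\]
with coefficients that are smooth on the scale $R$. By \eqref{eq:S3}, the transported pair solves the Euclidean Stokes system with a force error $F$ and a divergence error $g$ such that
\[
  \norm[H^{m-1}(K_6)]{F}\lesssim R^{-1},\qquad
  |\nabla^jF|\lesssim R^{-1}|y|^{-2}\quad(|y|\ge5),\qquad
  |\nabla^jg|\lesssim R^{-2}.
\]
The tube has length $2\pi R$ and volume $O(R^3)$. Hence, on $\R^3$,
\[
  \norm[L^{6/5}]{F}\lesssim R^{-1/6},\qquad \norm[H^{m-1}]{F}+\norm[H^m]{g}\lesssim R^{-1/2}.
\]
Since $L^{6/5}\subset\dot H^{-1}$, the difference $d$ between the transported velocity and the Euclidean solution satisfies $\norm[L^6(\R^3)]{d}+\norm[H^m(\R^3)]{\nabla d}\lesssim R^{-1/6}$. Restrict this to one period of $K_5$.
\end{proof}

\subsection{The unsteady Stokes operator}

The solution on $\R^3$ of $\kappa\partial_tw-\Delta w=\Pcal F$, $w(0)=0$, is
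\[
  \cT F(t)=\int_0^{t/\kappa}e^{\tau\Delta}\Pcal F(t-\kappa\tau)\dd\tau .
\]
Let $X^r=H^r(\R^3)+W^{m+1,\infty}(\R^3)$.

\begin{lemma}[Bounds uniform in the Reynolds number]
\label{lem:T}
Let $T\le1$. With all norms taken on $\R^3$ and as suprema over $[0,T]$,
\begin{align}
\label{eq:T1}
  \norm[C^\alpha]{\cT\diver\sigma}&\lesssim\norm[L^2\cap L^4]{\sigma},
  &\norm[C^{1,\alpha}]{\cT\diver\sigma}&\lesssim\norm[L^2\cap C^\alpha]{\sigma},\\
\label{eq:T2}
  \norm[X^{r+1/2}]{\cT\diver\sigma}&\lesssim\norm[H^r]{\sigma}\quad(r\ge0),
  &\norm[X^{m+1}]{\kappa\cT F}&\lesssim\kappa^{3/4}\norm[H^m]{F}.
\end{align}
At points whose distance from the support of $\sigma$ is always at least $d$,
\begin{equation}
\label{eq:T3}
  |\nabla^j\cT\diver\sigma|\lesssim d^{-1/2-j}\norm[L^2]{\sigma}.
\end{equation}
\end{lemma}

\begin{proof}
The heat estimate for homogeneous Littlewood--Paley blocks \cite[Chapter~2]{BCD} gives
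\begin{equation}
\label{eq:dyadic}
  \norm[L^p]{\dot\Delta_j\cT F}\lesssim\min(4^{-j},\kappa^{-1})\norm[L^p]{\dot\Delta_jF},\qquad 2\le p\le\infty .
\end{equation}
For $j<0$, use Bernstein's inequality from $L^2$ to $L^\infty$, together with
\[
  \sum_{j<0}2^{j/2}\lesssim1,\qquad
  \kappa\sum_{j<0}\min(4^{-j},\kappa^{-1})2^{3j/2}\lesssim\kappa^{3/4}.
\]
For $j\ge0$, take $p=4$ and $p=\infty$ for \eqref{eq:T1}, noting that $\alpha<1/4$, and $p=2$ for \eqref{eq:T2}. Finally, the kernel of $\nabla^je^{\tau\Delta}\Pcal\diver$ is $O((|X|+\sqrt\tau)^{-4-j})$. Its $L^2$ norm on $|X|\ge d$ is $O((d+\sqrt\tau)^{-5/2-j})$, and integration in $\tau$ gives \eqref{eq:T3}.
\end{proof}

\section{A resonant jet--wave interaction}
\label{sec:resonance}

Write $y^\perp=(-y_2,y_1)$. Fix a radial $\omega\in C_c^\infty(\{|y|<1\})$ with $0\le\omega\le1$ and $\omega(0)=1$. Put
\[
  y_*=(1/k,0),\qquad \gamma=n\Gamma k^{1-n},
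\]
so that $\Gamma^{1/2}\le\gamma\le\Gamma$.

\subsection{The annular field}

\begin{lemma}[Profiles of the jet]
\label{lem:profiles}
There are smooth compactly supported functions $U_0,G_0$ and a smooth divergence-free planar field $B_0$, depending only on $n$, such that $B_0,G_0$ are supported in $\{3/2\le|y|\le7/2\}$ and
\begin{equation}
\label{eq:profiles}
  U_0=\operatorname{Im}(y_1+iy_2)^n\ \text{ for }|y|\le2,\qquad
  -\Delta U_0=B_0\cdot\nabla G_0,\qquad G_0\ge0 .
\end{equation}
Moreover,
\begin{equation}
\label{eq:log}
  \norm[C^2]{\nabla\log(1+\Gamma^2G_0)}\lesssim k^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Obtain $U_0$ by multiplying the harmonic polynomial by a radial cutoff equal to one for $|y|\le2$ and to zero for $|y|\ge3$. In polar coordinates, $-\Delta U_0=f(|y|)\sin n\vartheta$ with $f$ supported in $[2,3]$. Let $\chi\ge0$ be smooth and radial, equal to one for $2\le|y|\le3$, and supported in the stated annulus. Set $N=6n^2$ and
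\[
  B_0=\chi y^\perp,\qquad G_0=(1+\norm[L^\infty]{f})\chi^N-n^{-1}f\cos n\vartheta .
\]
Since $B_0\cdot\nabla=\chi\partial_\vartheta$, \eqref{eq:profiles} holds. On $\supp f$ we have $G_0\ge1$, and elsewhere $G_0$ is a multiple of $\chi^N$. Thus $|\nabla^jG_0|\lesssim G_0^{1-j/N}$ for $j\le3$, and
\[
  |\nabla^j(\Gamma^2G_0)|\lesssim\Gamma^{2j/N}(1+\Gamma^2G_0).
\]
The chain rule bounds the left side of \eqref{eq:log} by $O(\Gamma^{6/N})=O(k^{1/2})$.
\end{proof}

The annular field is
\begin{equation}
\label{eq:ba}
  b^a_0=(\Gamma^{-1}B_0,\ \Gamma^2G_0).
\end{equation}
Its axial Lorentz force is $-\Gamma\Delta U_0$, which $\cS$ maps to the jet $\Gamma U_0e_z$. Its transverse force is only $O(\Gamma^{-2})$.

\subsection{The core field}

Define $W$ as the decaying solution of
\[
  (k^2-\Delta_y)\Big(W(|y|)\frac{y^\perp}{|y|}\Big)=\omega(y/\rho)^2\,\frac{y^\perp}\rho .
\]
For $r\ge\rho$, in terms of the modified Bessel functions $\mathrm I_1,\mathrm K_1$,
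\[
  W(r)=\mathrm K_1(kr)\int_0^\rho\mathrm I_1(kr')\,\omega(r'/\rho)^2\frac{r'^2}{\rho}\dd r'.
\]
Hence $W(1/k)\simeq k\rho^3$, and $A:=\Gamma/(\gamma W(1/k))\lesssim\rho^{-4}$. The core field is
\begin{equation}
\label{eq:bc}
  b^c_0=\omega(y/\rho)\Big(-\Gamma^{-2/3}A\cos(kz)\frac{y^\perp}\rho,\ \Gamma^{-1/3}\Big).
\end{equation}
It is divergence free, and
\begin{equation}
\label{eq:bc-size}
  \norm[H^{m+1}]{b^c_{0,y}}\lessapprox\Gamma^{-2/3},\qquad
  \norm[H^{m+1}]{b^c_{0,z}}\lessapprox\Gamma^{-1/3}.
\end{equation}
Its Lorentz force is purely transverse and equals $F^0+b^c_{0,y}\cdot\nabla_yb^c_{0,y}$, where
\[
  F^0=b^c_{0,z}\partial_zb^c_{0,y}=\Gamma^{-1}Ak\sin(kz)\,\omega(y/\rho)^2\frac{y^\perp}\rho .
\]
The field $F^0$ is divergence free, so it generates the torsional wave
\begin{equation}
\label{eq:v0}
  v^0:=\cS F^0=\frac k\gamma\sin(kz)\,\frac{W(|y|)}{W(1/k)}\,\frac{y^\perp}{|y|},
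  \qquad \norm[H^{m+1}(K_5)]{v^0}\lessapprox\Gamma^{-1}.
\end{equation}

\subsection{The pendulum and the initial data}

Near $y_*$ we use the coordinates and vector components
\[
  \xi=\big(\Gamma^{1/2}(y_1-1/k),\ \gamma y_2,\ kz\big),\qquad
  f^\sharp=(\Gamma^{1/2}f_1,\ \gamma f_2,\ kf_z),
\]
with $\xi_3$ lifted to $\R$. All three scale factors are at least one, so differentiation in $\xi$ costs no more than differentiation in $(y,z)$. Set
\[
  Q=\{|\xi_1|\le1,\ |\xi_2|\le4\},\qquad \cP(\xi)=(0,\ \sin\xi_3,\ \xi_2).
\]

\begin{lemma}[Resonance]
\label{lem:pendulum}
We have $\norm[C^2(Q)]{(\Gamma U_0e_z+v^0)^\sharp-k\cP}\lessapprox\Gamma^{-1/2}$.
\end{lemma}

\begin{proof}
The first component is bounded by \eqref{eq:v0}. The other two are
\[
  k\sin\xi_3\,\frac{J_1(y)}{J_1(y_*)},\qquad k\xi_2\,\frac{J_2(y)}{J_2(y_*)},
\]
where $J_1=W(|y|)y_1/|y|$, and $J_2=U_0/y_2$ is a homogeneous polynomial with $\Gamma J_2(y_*)=\gamma$. Near $y_*$, both quotients are fixed smooth functions of $ky$. They therefore equal $1+O(k\Gamma^{-1/2})$ in $C^2(Q)$.
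\end{proof}

The seed is a thin axial tube through the saddles of $\cP$:
\begin{equation}
\label{eq:seed}
  h_0=e^{-k/2}\,\omega\big((y-y_*)/\delta\big)e_z,\qquad \delta=e^{-10\alpha k}.
\end{equation}
Regard the three fields as fields on $\R^3$ through $\Psi$, and solve \eqref{eq:slow} with
\begin{equation}
\label{eq:data}
  b_0=b_0^a+b_0^c+h_0,\qquad
  u_0=\cS_{\R^3}\diver(b_0^a\otimes b_0^a+b_0^c\otimes b_0^c).
\end{equation}
These data belong to $\mathcal H^\infty$. Until Section~\ref{sec:proof}, $T^*$ denotes the lifespan of this solution.

Let $b^a,b^c,h$ solve the induction equation with velocity $u$ and the respective data. Their supports are carried by the flow and stay disjoint. Therefore
\[
  b=b^a+b^c+h,\qquad b\otimes b=b^a\otimes b^a+b^c\otimes b^c+h\otimes h .
\]
The data are invariant under the rotation $z\mapsto z+2\pi/k$. The Euclidean half-turn
\begin{equation}
\label{eq:halfturn}
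  (y_1,y_2,z)\mapsto(y_1,-y_2,-z)
\end{equation}
preserves $u_0$ and changes the sign of each magnetic field. By uniqueness, both symmetries persist.

\begin{remark}[Scale balance]
The wave is generated by the product $b^c_zb^c_y\approx\Gamma^{-1}$, which compensates the shear $\gamma\approx\Gamma$. The mean transverse stress of the core is only $|b^c_y|^2\approx\Gamma^{-4/3}$. The unequal splitting in \eqref{eq:bc} matters, since a transverse displacement of the annulus changes the jet by $\Gamma$ times that displacement.
\end{remark}

\section{Uniform control of the driving fields}
\label{sec:control}

Let $u^d=\cS_{\R^3}\diver(b^a\otimes b^a+b^c\otimes b^c)$. Subtracting its equation from \eqref{eq:slow} gives $u=u^d+w$, where
\begin{equation}
\label{eq:w}
  w=w^h+w^\kappa,\qquad w^h=\cT\diver(h\otimes h),\qquad
  w^\kappa=-\kappa\cT\big(\diver(u\otimes u)+\partial_tu^d\big).
\end{equation}
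On $K_5$ we decompose further, using the flat operator:
\begin{equation}
\label{eq:ud}
  u^d=v^a+v^c+w^R,\qquad v^a=\cS(b^a\cdot\nabla b^a),\qquad v^c=\cS(b^c\cdot\nabla b^c).
\end{equation}
All these velocities are divergence free and have the symmetries of $u$. Put
\[
  M=e^{\alpha k/2}.
\]

\begin{proposition}[Persistence of the pendulum]
\label{prop:control}
Suppose that $T\le1$, $T<T^*$, and $\norm[L^\infty(\R^3)]{h}\le M$ on $[0,T]$. Then, on $[0,T]$,
\begin{equation}
\label{eq:control1}
  \supp h\subset\{|\xi_1|\le\tfrac12,\ |\xi_2|\le3\},\qquad
  \norm[L^\infty(\R^3)]{u}\le\Pi,\qquad
  \norm[L^\infty(\R^3)]{w^h}\le e^{-3\alpha k},
\end{equation}
and
\begin{equation}
\label{eq:control2}
  u^\sharp=k\cP+\cE+(w^h)^\sharp,\qquad \norm[C^{1,\alpha}(Q)]{\cE}\le k^{-2}.
\end{equation}
\end{proposition}

The proof is a continuity argument and occupies this section. Write
\[
  b^a=(B,G)+\beta,\qquad (B,G)=\overline{b^a},\qquad
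  Z_a=\{1<|y|<4\},\qquad Z_c=K_{3\rho}.
\]
On an initial subinterval of $[0,T]$ we assume
\begin{gather}
\label{eq:H1}
  \supp b^a\subset\{\tfrac54\le|y|\le\tfrac{15}4\},\qquad
  \supp b^c\subset\{|y|\le2\rho\},\qquad \supp h\subset Q,\\
\label{eq:H2}
  \norm[C^\alpha(\R^3)]{w}+\norm[H^m(Z_a\cup Z_c)]{w}\le1,\\
\label{eq:H3}
  \norm[H^m]{b^c_y-b^c_{0,y}}\le\Gamma^{-3/4},\qquad
  \norm[H^m]{b^c_z-b^c_{0,z}}\le\Gamma^{-1/2},\\
\label{eq:H4}
  \norm[H^{m-1}]{\Gamma B-B_0}+\norm[H^{m-1}]{\Gamma^{-2}G-G_0}\le\Gamma^{-5/4},\\
\label{eq:H5}
  \norm[H^m]{b^a}\le\Gamma^{P_0},\qquad \norm[L^2]{\beta}\le\Gamma^{-P_1}.
\end{gather}
These conditions hold strictly at $t=0$. We shall improve each of them.

\subsection{Curvature, inertia and the far field of the seed}

\begin{lemma}[Remainders]
\label{lem:remainders}
If $P_3$ is sufficiently large, then $\norm[C^\alpha(\R^3)]{w^h}\le e^{-3\alpha k}$ and
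\[
  \norm[H^{m+1}(K_5)]{w^R}+\norm[C^{1,\alpha}(\R^3)]{w^\kappa}
  +\norm[H^{m+1}(Z_a\cup Z_c)]{w}\lesssim\Gamma^{-2P_1}.
\]
In particular, \eqref{eq:H2} improves.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:straight} bounds $w^R$ by $O(R^{-1/6}\Gamma^{2P_0})=O(\Gamma^{-2P_1})$. In the rest of the proof, norms are taken on $\R^3$.

The support of $h$ has volume $O(R\delta^2)$, so
\[
  \norm[L^2\cap L^4]{h\otimes h}\le\Pi M^2\delta^{1/2}=\Pi e^{-4\alpha k}.
\]
By \eqref{eq:T1}, this gives the bound for $w^h$.

By \eqref{eq:H3} and \eqref{eq:H5}, $\norm[H^{m+1}]{u^d}\le\Pi$; for the low frequencies we use the $L^{6/5}$ norm of the compactly supported stress. The induction equation and \eqref{eq:H2} bound $\partial_tb^a$ and $\partial_tb^c$ by $\Pi$ in $H^{m-1}$. Hence $\norm[H^m]{\partial_tu^d}\le\Pi$. Also $\norm[C^\alpha]{u}\le\Pi$ by \eqref{eq:H2}, and $\kappa^{1/2}\norm[L^2]{u}\le\Pi$ by the energy inequality. Thus
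\[
  \norm[L^2\cap C^\alpha]{\kappa u\otimes u}\le\kappa^{1/2}\Pi ,
\]
and Lemma~\ref{lem:T} yields $\norm[C^{1,\alpha}]{w^\kappa}\le\kappa^{1/2}\Pi$.

For the local higher norms, choose cutoffs $\chi_j(y)$, $0\le j\le2m+2$, that are smooth on the scale $\rho$, equal one on $Z_a\cup Z_c$, and are supported in $K_5$ at distance at least $\rho$ from $Q$. Arrange that $\chi_j=1$ on the $\rho$-neighborhood of $\supp\chi_{j+1}$. This is possible because $\rho\ll1/k$. By \eqref{eq:T3},
\[
  \norm[H^{m+1}]{\chi_jw^h}\le\Pi e^{-4\alpha k}.
\]
We claim that $\norm[H^{j/2}]{\chi_jw^\kappa}\le\kappa^{1/2}\Pi$. This holds for $j=0$. If it holds for some $j<2m+2$, then $\norm[H^{j/2}\cap L^\infty]{\chi_ju}\le\Pi$, and so
\[
  \norm[H^{j/2}]{\kappa\chi_j^2\,u\otimes u}\le\kappa\Pi .
\]
Apply \eqref{eq:T2} to this tensor and to $\partial_tu^d$, and apply \eqref{eq:T3} to $\kappa(1-\chi_j^2)u\otimes u$. This proves the claim for $j+1$. The last case gives the $H^{m+1}$ bound. Since the exponent in $\Pi$ is independent of $P_3$, we may take $P_3$ so large that $\kappa^{1/2}\Pi\lesssim\Gamma^{-2P_1}$.
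\end{proof}

\subsection{The jet and the wave}

Interpolation in \eqref{eq:H5}, with $m=10$ and $P_1=100P_0$, gives
\begin{equation}
\label{eq:interp}
  \norm[H^{m-1}]{\beta}\lesssim\Gamma^{-9P_0},\qquad
  \norm[H^2]{\beta}\lesssim\Gamma^{-0.79P_1},\qquad
  \norm[H^{m-1}]{b^a}\lesssim\Gamma^2,
\end{equation}
where the last bound also uses \eqref{eq:H4}. In $H^{m-2}$ we therefore have
\[
  b^a\cdot\nabla b^a=(B\cdot\nabla B,\ B\cdot\nabla G)+O(\Gamma^{-8P_0}),
\]
with $B\cdot\nabla B=O(\Gamma^{-2})$ and $B\cdot\nabla G=-\Gamma\Delta U_0+O(\Gamma^{-1/4})$. By \eqref{eq:S1} and \eqref{eq:S2},
\begin{equation}
\label{eq:va}
  v^a_y=O(\Gamma^{-2}),\qquad v^a_z=\Gamma U_0+O(\Gamma^{-1/4}),\qquad \tilde v^a=O(\Gamma^{-8P_0}),
\end{equation}
both in $H^m(K_5)$ and in $C^{m+1}(K_{1/2})$.

For the core, incompressibility shows that every term of the force contains the small component $b^c_y$:
\[
  b^c\cdot\nabla b^c=\big(b^c\cdot\nabla b^c_y,\ \ b^c_y\cdot\nabla_yb^c_z-b^c_z\diver_yb^c_y\big).
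\]
By \eqref{eq:bc-size} and \eqref{eq:H3},
\[
  \norm[H^{m-1}]{b^c\cdot\nabla b^c-F^0}\lessapprox\Gamma^{-\frac13-\frac34}+\Gamma^{-\frac23-\frac12}+\Gamma^{-\frac43}.
\]
The mean transverse force is $\diver_y\overline{b^c_y\otimes b^c_y}$. Consequently,
\begin{equation}
\label{eq:vc}
  \norm[H^{m+1}(K_5)]{v^c-v^0}\lessapprox\Gamma^{-13/12},\qquad
  \norm[H^{m+1}(K_5)]{\bar v^c_y}\lessapprox\Gamma^{-4/3}.
\end{equation}
By \eqref{eq:S2}, every derivative of $v^c$ is $O(1)$ on $Z_a$. By \eqref{eq:gap}, $\tilde v^c$ is therefore $O(k^{-\ell})$ in $H^{m+1}(Z_a)$ for every $\ell$. Recall that $\Gamma$ is a fixed power of $k$. Writing $\bar u=(V,U)$ and $u^{\rm ext}=u-v^a$, we obtain
\begin{gather}
\label{eq:ext}
  \norm[H^{m+1}(Z_a)]{u^{\rm ext}}\le1,\qquad
  \norm[H^{m+1}(Z_a)]{\tilde u^{\rm ext}}\lesssim\Gamma^{-2P_1},\\
\label{eq:uZa}
  \norm[H^m(Z_a)]{V}\lessapprox\Gamma^{-4/3},\qquad
  \norm[H^m(Z_a)]{U}\lesssim\Gamma,\qquad
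  \norm[H^m(Z_a)]{\tilde u}\lesssim\Gamma^{-8P_0}.
\end{gather}

\begin{lemma}[The core and the mean annular field]
\label{lem:means}
The bounds \eqref{eq:H3} and \eqref{eq:H4}, and the first two conditions in \eqref{eq:H1}, improve. Moreover, there are $z$-independent planar fields $q,r$ such that
\begin{equation}
\label{eq:qr}
  \nabla_yG=Gq+r,\qquad \norm[C^2]{q}+\norm[C^2]{r}\lesssim k^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The high-order zero of the jet gives
\[
  \norm[H^{m+1}(Z_c)]{\Gamma U_0}\lesssim\Gamma\rho^{n-m-1}\lessapprox\Gamma^{-1}.
\]
Let $\check u$ be $u$ multiplied by a cutoff supported in $Z_c$ and equal to one near $\{|y|\le2\rho\}$. By \eqref{eq:v0}, \eqref{eq:va}, \eqref{eq:vc} and Lemma~\ref{lem:remainders},
\[
  \norm[H^{m+1}]{\check u}\lessapprox\Gamma^{-1/4},\qquad \norm[H^{m+1}]{\check u_y}\lessapprox\Gamma^{-1}.
\]
For $i\in\{y,z\}$, the usual $H^m$ transport estimate reads
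\[
  \frac{\mathrm d}{\mathrm dt}\norm[H^m]{b^c_i-b^c_{0,i}}
  \lesssim\norm[H^{m+1}]{\check u}\big(\norm[H^m]{b^c_i-b^c_{0,i}}+\norm[H^{m+1}]{b^c_{0,i}}\big)
  +\norm[H^m]{b^c}\norm[H^{m+1}]{\check u_i}.
\]
The two deviations are thus $\lessapprox\Gamma^{-11/12}$ and $\lessapprox\Gamma^{-7/12}$, which improves \eqref{eq:H3}. Transverse speeds on the supports of $b^a$ and $b^c$ are $\lessapprox\Gamma^{-1}$, hence $o(\rho)$. This improves the two support conditions.

The averaged induction equation for $b^a$ is
\[
  (\partial_t+V\cdot\nabla_y)(B,G)=B\cdot\nabla_y(V,U)+\overline{\beta\cdot\nabla\tilde u-\tilde u\cdot\nabla\beta}.
\]
The last term is $O(\Gamma^{-7P_0})$ in $H^{m-1}$, by \eqref{eq:H5} and \eqref{eq:uZa}. The transport estimate gives $\norm[H^{m-1}]{\Gamma B-B_0}\lessapprox\Gamma^{-4/3}$. Let $\cG\ge0$ solve
\[
  (\partial_t+V\cdot\nabla_y)\cG=0,\qquad \cG(0)=\Gamma^2G_0 .
\]
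Since $B\cdot\nabla_yU=O(1)$ in $H^{m-1}$,
\[
  \norm[H^{m-1}]{\Gamma^{-2}\cG-G_0}\lessapprox\Gamma^{-4/3},\qquad \norm[H^{m-1}]{G-\cG}\lesssim1 .
\]
This improves \eqref{eq:H4}. Finally set
\[
  q=\nabla_y\log(1+\cG),\qquad r=(1+\cG-G)q+\nabla_y(G-\cG).
\]
The inverse flow of $V$ has bounded derivatives up to order three, so \eqref{eq:qr} follows from \eqref{eq:log}.
\end{proof}

\subsection{The top-order norm}

\begin{lemma}[Polynomial bound]
\label{lem:top}
We have $\norm[H^m]{b^a}\lesssim\Gamma^{c}$, with $c$ depending only on $m$. Thus the first bound in \eqref{eq:H5} improves if $P_0>c$.
\end{lemma}

\begin{proof}
In this proof write $b=b^a$ and $v=v^a$, and let $c$ denote exponents depending only on $m$. Put
\[
  D=(\nabla_y,\Gamma\partial_z),\qquad f'=(f_y,\Gamma^{-1}f_z),
\]
so that $f\cdot\nabla=f'\cdot D$. These weights remove the large shear: by \eqref{eq:uZa},
\begin{equation}
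\label{eq:Du}
  \norm[L^\infty(Z_a)]{Du'}\lesssim1 .
\end{equation}
Let $E=\sum_{|\mu|=m}\norm[L^2]{D^\mu b'}^2$, so that $\norm[H^m]{b}\lesssim\Gamma^2+\Gamma\sqrt E$. For $|\mu|=m$,
\[
  (\partial_t+u\cdot\nabla)D^\mu b'=b\cdot\nabla D^\mu v'+R_1,\qquad
  -\Delta D^\mu v'=b\cdot\nabla D^\mu b'+R_2,
\]
where
\begin{align*}
  R_1&=-[D^\mu,u'\cdot D]b'+[D^\mu,b'\cdot D]u'+b\cdot\nabla D^\mu(u^{\rm ext})',\\
  R_2&=[D^\mu,b\cdot\nabla]b'-D^\mu(\nabla p)',\qquad \Delta p=\partial_ib_j\,\partial_jb_i .
\end{align*}
Each term of $R_1$ with $m$ derivatives on $b$ is a product of entries of $Du'$ and $D^mb'$. By \eqref{eq:Du}, it is $O(\sqrt E)$ in $L^2$. The remaining terms involve at most $m-1$ derivatives of $b$, and either at most $m$ derivatives of $u$ or $m+1$ derivatives of $u^{\rm ext}$. They are $O(\Gamma^c)$ by \eqref{eq:interp}, \eqref{eq:ext} and \eqref{eq:uZa}. The tame product estimate and \eqref{eq:S3} also give
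\[
  \norm[L^2]{R_2}\lesssim\Gamma^c\norm[H^{m-1}]{b}\norm[H^m]{b},\qquad
  \norm[L^2]{D^\mu v'}\lesssim\Gamma^c\norm[H^{m-1}]{b}^2 .
\]
Test the two equations with $D^\mu b'$ and $D^\mu v'$ and add them. The two principal terms containing $b\cdot\nabla$ cancel. Dropping $\norm[L^2]{\nabla D^\mu v'}^2$ and using \eqref{eq:interp}, we get
\[
  \frac{\mathrm dE}{\mathrm dt}\lesssim E+\Gamma^c(1+\sqrt E)\lesssim E+\Gamma^{2c}.
\]
Since $E(0)\lesssim\Gamma^2$ and $t\le1$, the lemma follows.
\end{proof}

\subsection{Short-wave stability of the jet}

The next lemma is the main estimate. At the linear level, the transverse components of $\beta$ satisfy a closed system that does not contain $\nabla U$. The large coefficient $\nabla G$ enters only through the pressure.

\begin{lemma}[The oscillatory part]
\label{lem:oscillatory}
We have $\norm[L^2]{\beta}\lesssim\Gamma^{-1.3P_1}$. Thus the second bound in \eqref{eq:H5} improves.
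\end{lemma}

\begin{proof}
Write $\bar b=(B,G)$ and $v=\tilde v^a$, let $p$ be the pressure of $v$, and let $\norm{\cdot}$ be the $L^2(\M)$ norm. The oscillatory part of the Stokes equation is
\begin{equation}
\label{eq:osc-full}
  -\Delta v+\nabla p=\bar b\cdot\nabla\beta+\beta\cdot\nabla\bar b+N,
\end{equation}
where $N$ is the oscillatory part of $\beta\cdot\nabla\beta$. The transverse components satisfy
\begin{align}
\label{eq:osc-v}
  -\Delta v_y+\nabla_yp&=\bar b\cdot\nabla\beta_y+\beta_y\cdot\nabla_yB+N_y,\\
\label{eq:osc-b}
  (\partial_t+\bar u\cdot\nabla)\beta_y&=\bar b\cdot\nabla v_y-v_y\cdot\nabla_yB+\beta_y\cdot\nabla_yV+N' .
\end{align}
Here $N'$ collects the products of $\beta$ with $\tilde u$, and of $\bar b$ with $\tilde u^{\rm ext}$. By \eqref{eq:interp}, \eqref{eq:ext} and $\norm[H^3]{v}\lesssim\Gamma^2\norm[H^2]{\beta}$,
\[
  \norm{N}+\norm{N'}\lesssim\Gamma^{2-1.58P_1}\le\eta:=\Gamma^{-3P_1/2}.
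\]
Test \eqref{eq:osc-v} with $v_y$ and \eqref{eq:osc-b} with $\beta_y$. The terms containing $\bar b\cdot\nabla$ cancel, and $B,V$ are $O(1)$ in $C^3(Z_a)$. Hence
\begin{equation}
\label{eq:osc-energy}
  \frac12\frac{\mathrm d}{\mathrm dt}\norm{\beta_y}^2+\norm{\nabla v_y}^2
  \le\int p\,\diver_yv_y+C\big(\norm{\beta_y}^2+\norm{v_y}^2+\eta^2\big).
\end{equation}

To estimate the pressure, take the divergence of \eqref{eq:osc-full} and insert \eqref{eq:qr}:
\[
  \Delta p=2q\cdot(G\partial_z\beta_y)+2r\cdot\partial_z\beta_y
  +2\sum_{i,j\le2}\partial_iB_j\,\partial_j\beta_i+\diver N .
\]
The large term $G\partial_z\beta_y$ can be read off from \eqref{eq:osc-v}:
\[
  G\partial_z\beta_y=-\Delta v_y+\nabla_yp-B\cdot\nabla_y\beta_y-\beta_y\cdot\nabla_yB-N_y .
\]
All terms have zero mean and period $2\pi/k$ in $z$. By \eqref{eq:gap},
\[
  \norm[H^{-2}]{G\partial_z\beta_y}+\norm[H^{-2}]{\nabla\beta_y}
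  \lesssim k^{-1}\big(\norm{\nabla v_y}+\norm{p}+\norm{\beta_y}+\eta\big).
\]
Multiplication by $q$ or $r$ has norm $O(k^{1/2})$ on $H^{-2}$, and $\norm{p}\lesssim\norm[H^{-2}]{\Delta p}$. Therefore
\[
  \norm{p}\lesssim k^{-1/2}\big(\norm{\nabla v_y}+\norm{p}+\norm{\beta_y}\big)+\eta .
\]
For large $k$, the pressure on the right is absorbed. Insert the result into \eqref{eq:osc-energy} and use $\norm{v_y}\le k^{-1}\norm{\nabla v_y}$. All terms containing $v_y$ are absorbed by the dissipation, leaving
\[
  \frac{\mathrm d}{\mathrm dt}\norm{\beta_y}^2\lesssim\norm{\beta_y}^2+\eta^2 .
\]
As $\beta(0)=0$, we obtain $\norm{\beta_y}\lesssim\eta$. Finally $\partial_z\beta_z=-\diver_y\beta_y$, so \eqref{eq:gap} and interpolation with \eqref{eq:H5} give
\[
  \norm{\beta_z}\lesssim\norm[H^1]{\beta_y}\lesssim\eta^{9/10}\Gamma^{P_0/10}\le\Gamma^{-1.3P_1}. \qedhere
\]
\end{proof}

\subsection{Closing the continuity argument}

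\begin{proof}[Proof of Proposition~\ref{prop:control}]
By \eqref{eq:va}, \eqref{eq:vc} and Lemma~\ref{lem:remainders}, the field
\[
  u-w^h-\Gamma U_0e_z-v^0
\]
has transverse part $\lessapprox\Gamma^{-13/12}$ and axial part $\lesssim\Gamma^{-1/4}$ in $C^{1,\alpha}(K_5)$. Passing to $\sharp$-components multiplies these bounds by at most $\Gamma$ and $k$. With Lemma~\ref{lem:pendulum} we get $\norm[C^{1,\alpha}(Q)]{\cE}\lessapprox\Gamma^{-1/12}$, which implies \eqref{eq:control2}.

The functions $\xi_1$ and $\frac12\xi_2^2+\cos\xi_3$ are first integrals of $\cP$. Along a trajectory of $u$ in $Q$, their time derivatives are $O(k^{-2})$, because $w^h$ is exponentially small. On $\supp h_0$ we have $|\xi_1|+|\xi_2|\lesssim\Gamma\delta$. Thus $|\xi_1|=o(1)$ and $\xi_2^2\le4+o(1)$ on $\supp h$. This improves the last condition in \eqref{eq:H1}.

All of \eqref{eq:H1}--\eqref{eq:H5} have now been improved, so they hold on $[0,T]$. The bounds for $u$ and $w^h$ were obtained in Lemma~\ref{lem:remainders} and its proof.
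\end{proof}

\section{Amplification of the seed}
\label{sec:seed}

Set $t_1=\frac12-\alpha$ and $t_2=\frac12+\alpha$. In the exact pendulum flow, the seed would have size about $e^{-\alpha k}$ at time $t_1$ and about $e^{\alpha k}$ at time $t_2$.

\subsection{The weak phase}

\begin{lemma}[Lipschitz control of the back-reaction]
\label{lem:weak}
Under the hypotheses of Proposition~\ref{prop:control},
\[
  \norm[C^{1,\alpha}(Q)]{(w^h)^\sharp}\le k^{-2}\qquad\text{for }t\le\min(T,t_1).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:T1}, the conclusion holds as long as
\begin{equation}
\label{eq:weak}
  \norm[C^\alpha(\R^3)]{h}\le e^{-\alpha k/8}.
\end{equation}
This is true initially. We assume it on an initial interval and improve it.

The symmetric part of $\nabla_\xi\cP$ has eigenvalues $0$ and $\pm\frac12(1+\cos\xi_3)$. By \eqref{eq:control2}, the symmetric part of $\nabla_\xi u^\sharp$ has norm at most $k+1$ on the convex set $Q$, and $[\nabla_\xi u^\sharp]_{C^\alpha(Q)}\lesssim k$. Along a trajectory, $\frac{\mathrm d}{\mathrm dt}h^\sharp=h^\sharp\cdot\nabla_\xi u^\sharp$. Hence
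\[
  \norm[L^\infty]{h^\sharp(t)}\le ke^{-k/2}e^{(k+1)t}.
\]
Two trajectories $\xi,\xi'$ in $\supp h$ approach each other at an exponential rate of at most $k+1$. The quotient $\Lambda=|h^\sharp(\xi)-h^\sharp(\xi')|/|\xi-\xi'|^\alpha$ therefore satisfies
\[
  \dot\Lambda\le(1+\alpha)(k+1)\Lambda+Ck\norm[L^\infty]{h^\sharp},\qquad
  \Lambda(0)\lesssim ke^{-k/2}\delta^{-\alpha}.
\]
Such pairs determine the H\"older seminorm, since $h$ vanishes on the boundary of its support. For $t\le t_1$ we obtain
\[
  \norm[C^\alpha(\R^3)]{h}\le\Pi\exp\Big(k\big[-\tfrac12+10\alpha^2+(1+\alpha)(\tfrac12-\alpha)\big]\Big)\le\Pi e^{-\alpha k/4},
\]
because the bracket equals $-\alpha/2+9\alpha^2$ and $\alpha\le1/40$. This improves \eqref{eq:weak}.
\end{proof}

\subsection{Stretching of a field line}

\begin{proposition}[Magnetic lower bound]
\label{prop:growth}
There is a first time $t_*$ at which $\norm[L^\infty(\R^3)]{h(t_*)}=M$. It satisfies $t_*<T^*$ and $t_*\le t_2$.
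\end{proposition}

\begin{proof}
Suppose that $\norm[L^\infty]{h(t)}<M$ for all $t\le t_2$ with $t<T^*$. By Proposition~\ref{prop:control}, \eqref{eq:H3} and \eqref{eq:H5}, both $u$ and $b$ are uniformly bounded for these times. Lemma~\ref{lem:continuation} gives $T^*>t_2$. We may therefore use Proposition~\ref{prop:control} and Lemma~\ref{lem:weak} with $T=t_2$.

By the symmetry \eqref{eq:halfturn}, the second and third components of $\cE$ and of $(w^h)^\sharp$ vanish on the line $\xi_2=\xi_3=0$. In particular, the particle starting at $\xi=0$ stays on that line. Consider a second particle, starting at
\[
  \xi=(0,0,a_0),\qquad a_0=k^{-2}e^{-kt_2},
\]
and put $a_\pm=\xi_3\pm\xi_2$ along its path. By \eqref{eq:control2},
\[
  \dot a_\pm=\pm ka_\pm+O(k|\xi_3|^3)+O\big(k^{-2}(|a_+|+|a_-|)\big)
  +O\big(|(w^h)^\sharp_2|+|(w^h)^\sharp_3|\big).
\]
We claim that on $[0,t_2]$,
\begin{equation}
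\label{eq:cone}
  |a_-|\le2a_+,\qquad \tfrac12a_0e^{(k-1)t}\le a_+\le k^{-1}.
\end{equation}
Assume this on an initial interval. The first two errors are then $O(k^{-1}a_+)$. For $t\le t_1$, so is the third, by Lemma~\ref{lem:weak} and the symmetry. For $t\ge t_1$, we have $a_+\gtrsim k^{-2}e^{-2\alpha k}$, while the third error is $O(\Gamma e^{-3\alpha k})$ by \eqref{eq:control1}. In both cases
\[
  |\dot a_\pm\mp ka_\pm|\le a_+ .
\]
It follows that $a_0e^{(k-1)t}\le a_+\le a_0e^{(k+1)t}\le3k^{-2}$ and $|a_-|\le a_+$. This proves \eqref{eq:cone} by continuity. At time $t_2$, the two particles are thus at $\xi$-distance $\gtrsim k^{-2}$.

Initially they are joined by a segment of length $a_0$ on which $h_0^\sharp=(0,0,ke^{-k/2})$. Since $h$ is frozen into the flow, the image of this segment is an integral curve of $h^\sharp(t_2)$, with parameter length $a_0/(ke^{-k/2})$. Hence
\[
  \norm[L^\infty]{h^\sharp(t_2)}\gtrsim k^{-2}\,\frac{ke^{-k/2}}{a_0}=ke^{\alpha k}.
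\]
Therefore $\norm[L^\infty(\R^3)]{h(t_2)}\gtrsim\Gamma^{-1}e^{\alpha k}$, which exceeds $M$ for large $k$. This is a contradiction.
\end{proof}

\section{Proof of exponential amplification and generic growth}
\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\alpha=1/(40s)$ and $k=\lceil\varepsilon^{-2}\rceil$. Then $e^{-k/2}\delta^{-s}=e^{-k/4}$, so the seed is bounded in $C^s$. The driving fields have size $O(\Gamma^2)$, and each derivative costs at most $\rho^{-1}\le\Gamma$. Thus the data \eqref{eq:data} satisfy
\[
  \norm[L^2(\R^3)]{\nabla^ju_0}+\norm[L^2(\R^3)]{\nabla^jb_0}\lesssim R\,\Gamma^{4+j},\qquad 0\le j\le s .
\]
Apply \eqref{eq:rescale} with $L=\Gamma$, and let $t_\varepsilon=\Gamma^2t_*/(\nu\kappa)$, with $t_*$ from Proposition~\ref{prop:growth}. Then
\[
  \norm[H^s]{u_0^*}+\norm[H^s]{b_0^*}\lesssim\nu\kappa^{1/2}R\,\Gamma^{9/2},\qquad
  \sup_{t\le t_\varepsilon}\norm[L^\infty]{u^*(t)}\le\nu\kappa\Pi ,
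\]
where the second bound uses \eqref{eq:control1} on $[0,t_*]$. After increasing $P_3$, independently of $s$, both quantities are $O(\nu k^{-1})$. They are less than $\varepsilon$ when $\varepsilon$ is small.

With the absolute constant $p=n^2(2+P_3)/2$, we have $t_\varepsilon\le k^p/\nu\le\varepsilon^{-2p-1}$ for small $\varepsilon$. Since the three magnetic supports are disjoint,
\[
  \norm[L^\infty]{b^*(t_\varepsilon)}\ge\nu\kappa^{1/2}\Gamma^{-1}M=\nu k^{-p/2}e^{\alpha k/2}>e^{1/\varepsilon}.
\]
This proves the theorem with $C_*=2p+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
For an integer $\ell\ge1$, let $O_\ell\subset\mathcal H^s$ be the set of data such that
\[
  \norm[L^\infty]{b(t)}>\ell e^{t^\theta}\qquad\text{for some }t<T^* .
\]
This set is open by Lemma~\ref{lem:stability}. Let $O$ be the interior of $\{T^*<\infty\}$. We show that $O\cup O_\ell$ is dense.

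A nonempty open set that is not contained in $O$ contains the datum of a global solution $(u,b)$. It also contains a relative $H^{s'}$-ball around that datum, where $s'=s$ if $s<\infty$, and $s'\ge3$ is some integer if $s=\infty$. Take $\varepsilon$ much smaller than the radius of this ball, and let $(u',b')$ be the solution from Theorem~\ref{thm:main} with index $s'$. Since $t_\varepsilon^\theta\le\varepsilon^{-1/2}$, we may arrange that
\[
  \norm[L^\infty]{b'(t_\varepsilon)}>\ell e^{t_\varepsilon^\theta}+1 .
\]
For $Y\in\R^3$, the sum $(u,b)+(u',b')(\cdot-Y)$ solves \eqref{eq:MHD} on $[0,t_\varepsilon]$ up to cross terms. These tend to zero in $L^1(0,t_\varepsilon;L^2)$ as $|Y|\to\infty$, by dominated convergence in time. By Lemma~\ref{lem:stability}, for large $|Y|$ the exact solution with the summed data exists on $[0,t_\varepsilon]$ and is uniformly close to the sum. Because $b(t_\varepsilon)$ vanishes at infinity, the summed data belong to $O_\ell$ for large $|Y|$. They also lie in the given open set.

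By Baire's theorem, $\bigcap_\ell(O\cup O_\ell)$ is a dense $G_\delta$ set. If one of its elements has a global solution, then it lies in every $O_\ell$. Since $\norm[L^\infty]{b(t)}$ is bounded on bounded time intervals, \eqref{eq:generic} follows.
\end{proof}

\section{Concluding remarks}

Magnetic instability of the zero state is therefore present at every level of regularity. Viscosity keeps the velocity small, but a weak Lorentz force can act for a very long time, and the resulting strain can be exponentially larger than any fixed Sobolev norm of the data would suggest. Any proof of global regularity for small data in $H^s(\R^3)$ would have to allow the growth \eqref{eq:generic}.

Two questions remain. The construction uses three dimensions essentially, and we do not know whether Theorem~\ref{thm:main} holds in the plane. It is also natural to ask whether the amplified seed can drive a faster copy of the mechanism, and so produce a finite-time singularity from smooth data. Our estimates give no control of the shape of the seed after time $t_1$, which such an iteration would need.

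\appendix

\section{Continuation and a posteriori stability}
\label{app}

The Moser product and commutator estimates give, for $j\ge1$ and classical solutions of \eqref{eq:MHD},
\begin{equation}
\label{eq:Hj}
  \frac{\mathrm d}{\mathrm dt}\norm[H^j]{(u,b)}^2\le C_{j,\nu}\big(\norm[L^\infty]{\nabla u}+\norm[L^\infty]{b}^2\big)\norm[H^j]{(u,b)}^2 .
\end{equation}
Indeed, write the Lorentz force in divergence form. Every nonlinear term is then bounded by $C\norm[L^\infty]{\nabla u}\norm[H^j]{(u,b)}^2+C\norm[L^\infty]{b}\norm[H^j]{b}\norm[H^j]{\nabla u}$, and the last factor is absorbed by the viscosity.

\begin{lemma}[Continuation]
\label{lem:continuation}
If a solution with data in $\mathcal H^\infty$ has $T^*<\infty$, then $\norm[L^\infty]{u}+\norm[L^\infty]{b}$ is unbounded on $[0,T^*)$.
\end{lemma}

\begin{proof}
This is the logarithmic argument of \cite{BKM}; constants may depend on the solution. Suppose both norms are bounded. By the energy inequality, $b\otimes b-u\otimes u$ is bounded in $L^2\cap L^\infty$. Duhamel's formula and the dyadic heat estimate, as in \eqref{eq:dyadic}, show that $u$ is bounded in $B^1_{\infty,\infty}\subset C^\alpha$. With $N(t)=2+\sup_{\tau\le t}\norm[C^\alpha]{b(\tau)}$, the same estimate and logarithmic interpolation give
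\[
  \norm[C^\alpha]{\nabla u(t)}\le CN(t),\qquad \norm[L^\infty]{\nabla u(t)}\le C\log N(t).
\]
The H\"older transport estimate for $b$ yields $N(t)\le N(0)+C\int_0^tN\log N$. Hence $N$ and $\norm[L^\infty]{\nabla u}$ are bounded. By \eqref{eq:Hj}, the solution extends beyond $T^*$, a contradiction.
\end{proof}

By \eqref{eq:rescale}, the same statement holds for \eqref{eq:slow}.

\begin{lemma}[Stability]
\label{lem:stability}
Let $(u^j,b^j)$ be bounded in $C([0,T];\mathcal H^3)$ and solve \eqref{eq:MHD} up to residuals tending to zero in $L^1(0,T;L^2)$. Consider data that are bounded in $\mathcal H^3$ and whose $L^2$ distance from $(u^j,b^j)(0)$ tends to zero. For large $j$, the exact solutions with these data exist on $[0,T]$, and their distance from $(u^j,b^j)$ tends to zero in $L^\infty(0,T;W^{1,\infty})$.
\end{lemma}

\begin{proof}
In the $L^2$ estimate for the difference, the Gronwall coefficient is $C\norm[L^\infty]{\nabla(u^j,b^j)}$. The difference therefore tends to zero in $L^2$, uniformly on the part of $[0,T]$ where it is defined. As long as it is at most one in $W^{1,\infty}$, \eqref{eq:Hj} bounds the exact solution in $H^3$, uniformly in $j$. The inequality
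\[
  \norm[W^{1,\infty}]{f}\le C\norm[L^2]{f}^{1/6}\norm[H^3]{f}^{5/6}
\]
then improves that assumption and proves the lemma.
\end{proof}

\end{document}
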